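\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Universal $\CH_0$-triviality and $R$-equivalence on threefolds]
{Universal $\CH_0$-triviality and $R$-equivalence\\ on unirational threefolds}
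\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective model of the complex threefold
$y^2=(t^5-t)^2x^3+u^6+u^4+u^2+1$.
We show that $X$ is unirational and universally $\CH_0$-trivial,
but not universally $R$-trivial.
Thus $X$ has an integral Chow decomposition of the diagonal, although it is
not $\A^1$-connected, retract rational or stably rational.
Fiammengo and L\"uders recently found a fourfold with these properties.
Three is the smallest possible dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety.
One calls $X$ \emph{universally $R$-trivial} if, over every field $F\supset\CC$,
any two points of $X(F)$ are joined by a chain of $F$-rational curves.
By Asok and Morel \cite[\S2.4]{AM}, this is the same as $\A^1$-connectedness.
The additive counterpart is \emph{universal $\CH_0$-triviality}, which asks that
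$\CH_0(X_F)=\Z$ for every such $F$, or equivalently that $X$ have an integral
Chow decomposition of the diagonal. There are implications
\begin{equation}\label{eq:chain}
\begin{split}
\text{stably rational}&\Rightarrow\text{retract rational}
\Rightarrow\text{universally $R$-trivial}\\
&\Rightarrow\text{universally $\CH_0$-trivial}.
\end{split}
\end{equation}
Since the work of Voisin \cite{V15}, many varieties have been proved stably
irrational by showing that they lack the last property.

One would like to know how much is lost along \eqref{eq:chain}.
Barlow surfaces are universally $\CH_0$-trivial and of general type \cite{V17},
so the problem concerns rationally connected varieties.
For these, Schreieder asked whether universal $\CH_0$-triviality implies stable
rationality, and Hotchkiss and Stapleton asked whether it implies universal
$R$-triviality (see \cite[\S1.3]{HS} and \cite[Questions 1.1, 1.2]{FL}).
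Fiammengo and L\"uders have answered both questions in dimension at least four.

\begin{theorem}[{\cite[Theorem 1.3]{FL}}]\label{thm:FL}
There is a smooth projective unirational complex fourfold which is universally
$\CH_0$-trivial but not universally $R$-trivial.
\end{theorem}

Rationally connected curves and surfaces are rational.
This leaves the case of threefolds, which we settle here.

\begin{theorem}[see Theorem \ref{thm:main} and Corollary \ref{cor:main}]
\label{thm:intro}
Let $X$ be a smooth projective model of the complex threefold
\begin{equation}\label{eq:intro}
y^2=(t^5-t)^2x^3+u^6+u^4+u^2+1 .
\end{equation}
Then $X$ is unirational and universally $\CH_0$-trivial, but not universally
$R$-trivial. In particular, it is not $\A^1$-connected, retract rational or
stably rational. Moreover, every dominant rational map
$\P^3\dashrightarrow X$ has degree divisible by $3$.
\end{theorem}

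The coordinate $t$ fibres $X$, birationally, in del Pezzo surfaces of degree one.
We prove the same assertions for the very general member of a two-parameter
family containing \eqref{eq:intro}.
Taking products with projective spaces gives the answer in every dimension.

\begin{corollary}
Let $n\ge1$. The following conditions are equivalent.
\begin{enumerate}
\item Every smooth projective rationally connected complex $n$-fold which is
universally $\CH_0$-trivial is universally $R$-trivial.
\item We have $n\le2$.
\end{enumerate}
The same holds with ``retract rational'' or ``stably rational'' in place of
``universally $R$-trivial''.
\end{corollary}

The obstruction comes from reduction modulo $3$.
It has to be invisible to zero-cycles, so we use a form of weight two,
\[
\Theta=x\cdot\Bigl(\frac{du\wedge dt}{y}\Bigr)^{\otimes2},
\]
rather than an ordinary differential form.
In characteristic $3$ it has no poles along any family of rational curves.
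Since tensor powers of $\Omega^2$ are $\P^1$-invariant, it is constant along
those curves, and a descent along Frobenius then shows that the reduction of
\eqref{eq:intro} is not separably uniruled (Theorem \ref{thm:rigid}).
On the other hand, the roots of $t^5-t$ together with $\infty$ are the vertices
of an octahedron. Its symmetries, along with $u\mapsto-u$ and $y\mapsto-y$,
reduce the computation of $\CH_0$ to rational varieties and conic bundles.

\begin{remark}
\begin{enumerate}
\item The two halves of the argument have the same origins as in \cite{FL}.
Reduction to an inseparable cover is Koll\'ar's method \cite{K95}, which
Totaro \cite{T} adapted to zero-cycles.
That tensor differential forms obstruct universal $R$-triviality is an
observation of Colliot-Th\'el\`ene (see \cite[Proposition 3.2]{FL}).
Computing $\CH_0$ from the quotients by a supply of automorphisms goes back to
Inose and Mizukami \cite{IM}.
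\item The fourfold of Theorem \ref{thm:FL} is a conic bundle over $\P^3$,
obtained by lifting a Frobenius incidence variety from characteristic $2$.
Our reduction is singular. We work only with its function field, and need no
information on a resolution of its singularities.
\end{enumerate}
\end{remark}

The paper is arranged as follows.
In \S\ref{sec:reminders} we collect the facts on zero-cycles and $R$-equivalence
that we use.
In \S\ref{sec:main} we state the main result for the whole family, and deduce
its assertion on $R$-equivalence from Theorem \ref{thm:rigid}.
That theorem is proved in \S\ref{sec:form}.
Universal $\CH_0$-triviality is proved in \S\ref{sec:CH0}, and unirationality in
\S\ref{sec:unirat}.

We mention some further related work.
Krylov and Okada \cite{KO} used reduction modulo $p$ to disprove universal
$\CH_0$-triviality for very general del Pezzo fibrations of low degree.
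The first unirational del Pezzo surfaces of degree one and Picard rank one
were found by Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}.
The paper \cite{FL} also contains a sevenfold which has unirational
parametrizations of coprime degrees and is not $\A^1$-connected.
It reports an independent example of Ottem that uses such parametrizations;
we have not seen that example.
Our threefolds have no parametrizations of coprime degrees.

\section{Reminders on zero-cycles and $R$-equivalence}\label{sec:reminders}

Varieties are integral.
For a smooth projective complex variety $V$ and a field $F\supset\CC$, we write
$A_0(V_F)\subset\CH_0(V_F)$ for the subgroup of classes of degree zero.
The following facts are standard.
\begin{enumerate}[(Z1)]
\item\label{Z1}
Every class in $\CH_0(V_F)$ is represented by a cycle supported in any given
dense open subset (Chow's moving lemma).
\item\label{Z2}
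The group $\CH_0(V_F)$ is a stable birational invariant of $V$
\cite[Theorem 3.3, Example 16.1.11]{Fu}.
\item\label{Z3}
Let $q\colon V\dashrightarrow W$ be a dominant generically finite rational map
of smooth projective varieties. The closure of its graph induces maps $q_*$
and $q^*$ between $\CH_0(V_F)$ and $\CH_0(W_F)$, which respect the subgroups
$A_0$ \cite[\S16.1]{Fu}.
Over a small enough open subset of $W$, they are the push-forward and the
pull-back of cycles along a finite \'etale cover.
By (Z\ref{Z1}), birational automorphisms therefore act on $\CH_0(V_F)$, we have
$q_*q^*=\deg q$, and $q^*q_*=1+\iota_*$ if $q$ has degree two with covering
involution $\iota$.
\end{enumerate}

\begin{definition}
A finitely generated field $K/\CC$ is \emph{trivial away from $2$} if
$A_0(V_F)\otimes\Z[1/2]=0$ for every field $F\supset\CC$, where $V$ is a smooth
projective model of $K$.
\end{definition}

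By (Z\ref{Z2}), the choice of $V$ does not matter, and purely transcendental
fields have this property.

\begin{lemma}\label{lem:conic}
The function field of a smooth conic over $\CC(\P^2)$ is trivial away from $2$.
\end{lemma}

\begin{proof}
Choose a smooth projective model $V$ with a morphism $\pi\colon V\to\P^2$ whose
generic fibre is the conic. Let $D\subset V$ be the closure of an effective
divisor of degree two on that fibre. Let $U\subset\P^2$ be a dense open subset
over which $\pi$ is a smooth conic bundle and $D$ is finite.
For a closed point $z$ of $\pi^{-1}(U)_F$ we have
\begin{equation}\label{eq:conic}
2z=D\cdot\pi^*\pi_*z\quad\text{in }\CH_0(V_F).
\end{equation}
Indeed, both sides are divisors of the same degree on the fibre through $z$,
and the degree map is injective on the Picard group of a smooth conic.
By (Z\ref{Z1}), formula \eqref{eq:conic} holds for all $z\in\CH_0(V_F)$.
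As $A_0(\P^2_F)=0$, we get $2A_0(V_F)=0$.
\end{proof}

\begin{lemma}[cf.\ \cite{IM}]\label{lem:klein}
Let $K/K_0$ be a Galois extension of finitely generated fields over $\CC$ with
group $(\Z/2)^2$. If the three intermediate quadratic extensions of $K_0$ are
trivial away from $2$, then so is $K$.
\end{lemma}

\begin{proof}
Let $V$ be a smooth projective model of $K$.
By (Z\ref{Z3}), each of the three involutions in the Galois group acts on
$A_0(V_F)\otimes\Z[1/2]$ as $-1$.
One of them is the product of the other two, so it also acts as $+1$.
Hence this group is zero.
\end{proof}

For a projective scheme $V$ over a ring $A$ and a field $F$ over $A$,
\emph{$R$-equivalence} on $V(F)$ is the equivalence relation generated by
$h(0)\sim h(\infty)$, where $h\colon\P^1_F\to V$ runs over the $A$-morphisms.
The next lemma is well known (see \cite{K04} and \cite[Lemma 2.8]{FL}).
We recall the proof, since we apply it to a singular scheme.

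\begin{lemma}\label{lem:sp}
Let $A$ be a discrete valuation ring with fraction field $K$ and residue field
$\kappa$, and let $\sV$ be a projective $A$-scheme. Then the reduction map
$\sV(K)=\sV(A)\to\sV(\kappa)$ respects $R$-equivalence.
\end{lemma}

\begin{proof}
A morphism $\P^1_K\to\sV$ extends to a morphism $\Sigma\to\sV$, where $\Sigma$
is obtained from $\P^1_A$ by successively blowing up closed points of the
special fibre. The points $0$ and $\infty$ extend to sections of $\Sigma$.
So it is enough to see that $\Sigma(\kappa)$ is a single $R$-equivalence class.
This holds for $\P^1_A$.
It passes from $\Sigma$ to the blow-up $\Sigma'$ at a closed point, for two
reasons. Every non-constant morphism $\P^1_\kappa\to\Sigma$ lifts to $\Sigma'$.
And two distinct points of $\Sigma'(\kappa)$ with the same image lie on the
exceptional curve, which in that case is $\P^1_\kappa$.
\end{proof}

\section{The threefolds and the main result}\label{sec:main}

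For elements $\alpha,\beta$ of a ring, put
\[
b(t)=t^5-t,\qquad f(u)=u^6+\alpha u^4+\beta u^2+1,
\]
and consider the hypersurface in $\A^4$ given by
\begin{equation}\label{eq:X}
y^2=b(t)^2x^3+f(u).
\end{equation}
Over any field it is geometrically integral, because the right hand side has
odd degree in $x$. We also put
\[
\delta=\alpha\beta(\alpha^2\beta^2-\alpha^3-\beta^3).
\]

\begin{definition}
A pair $(\alpha,\beta)\in\CC^2$ is \emph{admissible} if the field
$\Q(\alpha,\beta)$ has a discrete valuation ring of residue characteristic $3$
which contains $\alpha$ and $\beta$, and in which $\delta$ is a unit.
\end{definition}

The pair $(1,1)$ is admissible, since then $\delta=-1$.
So is every algebraically independent pair, by the Gauss extension of the
$3$-adic valuation.

\begin{theorem}\label{thm:main}
Let $(\alpha,\beta)\in\CC^2$ be such that $f$ has distinct roots.
Let $V\subset\P^4_\CC$ be the closure of \eqref{eq:X}, and let $X\to V$ be a
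projective resolution of singularities.
\begin{enumerate}
\item $X$ is unirational.
\item $X$ is universally $\CH_0$-trivial.
\item Suppose that $(\alpha,\beta)$ is admissible, and let $K'/\CC(X)$ be a
finite extension of degree prime to $3$. Then the generic point
$\eta\in X(K')$ is not $R$-equivalent to any point of $X(\CC)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
If moreover $(\alpha,\beta)$ is admissible, then $X$ is not universally
$R$-trivial, $\A^1$-connected, retract rational or stably rational, and every
dominant rational map $\P^3\dashrightarrow X$ has degree divisible by $3$.
\end{corollary}

\begin{proof}
Part (3) with $K'=\CC(X)$ shows that $X$ is not universally $R$-trivial.
The next three assertions follow from \cite[\S2.4]{AM} and \eqref{eq:chain}.
Given a dominant map $\psi\colon\P^3\dashrightarrow X$, take $K'=\CC(\P^3)$.
Join the generic point of $\P^3$ by a line to a complex point at which $\psi$ is
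defined. The image of this line joins $\eta\in X(K')$ to a point of $X(\CC)$.
Hence $3$ divides $[K':\CC(X)]$.
\end{proof}

All the properties in Theorem \ref{thm:intro} are birational invariants of
smooth projective complex varieties (see \cite{CTS} for $R$-equivalence).
So that theorem is the case $\alpha=\beta=1$.

Parts (1) and (2) of Theorem \ref{thm:main} are proved in \S\ref{sec:unirat} and
\S\ref{sec:CH0}, respectively. Part (3) rests on the following statement.

\begin{theorem}\label{thm:rigid}
Let $k$ be a field of characteristic $3$, and let $\alpha,\beta\in k$ satisfy
$\delta\ne0$. Let $\kappa=k(x,y,u,t)$ be the function field of \eqref{eq:X}.
Let $L/k$ be a finitely generated extension, and let
$\kappa\hookrightarrow L(s)$ be a $k$-embedding into the rational function
field in one variable. If $du\wedge dt\neq0$ in $\Omega^2_{L(s)/k}$, then
$\kappa\subset L$.
\end{theorem}

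\begin{proof}[Proof of Theorem \ref{thm:main} (3), assuming Theorem \ref{thm:rigid}]
Suppose the contrary. Then $\eta\in V(K')$ is $R$-equivalent to a point
$P\in V(\CC)$. The extension $K'$, the point $P$ and the chain of rational
curves involve only finitely many complex numbers. Hence there are a finitely
generated subfield $k_1\subset\CC$ containing $\alpha$ and $\beta$, and a finite
extension $K_1'$ of $K_1=k_1(V)$ of degree prime to $3$, such that
$P\in V(k_1)$ and $\eta$ is $R$-equivalent to $P$ in $V(K_1')$.

Extend the given valuation of $\Q(\alpha,\beta)$ to a discrete valuation of
$k_1$, with valuation ring $\sO$ and residue field $k$.
Let $\sV\subset\P^4_\sO$ be defined by the homogenization of \eqref{eq:X}.
The affine part $V_0$ of its special fibre is integral, and its function field
is a field $\kappa$ as in Theorem \ref{thm:rigid}.
The local ring $A$ of $\sV$ at the generic point of $V_0$ has fraction field
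$K_1$ and residue field $\kappa$. Its maximal ideal is generated by a uniformizer
of $\sO$, so $A$ is a discrete valuation ring.

Since $K_1'/K_1$ is separable, its degree is the sum, over the extensions of
this valuation, of the ramification index times the residue degree.
Thus some extension $A'$ has residue field $\kappa'$ of degree prime to $3$ over
$\kappa$. In particular, $\kappa'/\kappa$ is separable.
Let $\eta_0\in V_0(\kappa')$ be the point given by the inclusion
$\kappa\subset\kappa'$. It is the reduction of $\eta$.
By Lemma \ref{lem:sp}, applied over $A'$, it is $R$-equivalent in
$\sV(\kappa')$ to the reduction of $P$.
The latter lies in $\sV(k)$, so it differs from $\eta_0$.
Consequently there is a $k$-morphism
\[
h\colon\P^1_{\kappa'}\to\sV\otimes_\sO k
\quad\text{with}\quad h(0)=\eta_0,\quad h(\infty)\ne\eta_0 .
\]

On local rings, $h$ induces a $k$-homomorphism
$\kappa\to\kappa'[s]_{(s)}$, whose composite with evaluation at $s=0$ is the
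inclusion $\kappa\subset\kappa'$.
The field $\kappa'$ is finite and separable over $k(x,u,t)$, so
$du\wedge dt\ne0$ in $\Omega^2_{\kappa'/k}$.
It follows that the image of $du\wedge dt$ in the free module
$\Omega^2_{\kappa'[s]_{(s)}/k}$ is nonzero, and hence so is its image in
$\Omega^2_{\kappa'(s)/k}$.
By Theorem \ref{thm:rigid}, the homomorphism $\kappa\to\kappa'(s)$ has image in
$\kappa'$. This means that $h$ is constant, a contradiction.
\end{proof}

\section{A form of weight two in characteristic three}\label{sec:form}

In this section we prove Theorem \ref{thm:rigid}, and we keep its notation.

\subsection{The form}
We write $b,b',b''$ for $b(t)$ and its derivatives, and likewise $f,f',f''$.
In characteristic $3$ we have
\[
b=t(t^4-1),\qquad b'=-(t^4+1),\qquad b''=-t^3,\qquad f''=-\beta .
\]
The discriminant of $U^3+\alpha U^2+\beta U+1$ equals
$\alpha^2\beta^2-\alpha^3-\beta^3$ in $k$. As $\delta\ne0$, the polynomial $f$
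is separable, and we obtain:
\begin{equation}\label{eq:coprime}
\text{each of the pairs }(b,b'),\ (b',b''),\ (f,f'),\ (f',f'')
\text{ is coprime.}
\end{equation}

Since $d(x^3)=0$, differentiating \eqref{eq:X} gives
\begin{equation}\label{eq:diff}
2y\,dy=2bb'x^3\,dt+f'\,du .
\end{equation}
Taking the exterior product with $dt$ or with $du$, we find three expressions
for one element of $\Omega^2_{\kappa/k}$:
\begin{equation}\label{eq:omega}
\omega:=\frac{du\wedge dt}{y}=\frac{2\,dy\wedge dt}{f'}
=\frac{du\wedge dy}{bb'x^3}.
\end{equation}
We set
\[
\Theta:=x\cdot\omega\otimes\omega\in(\Omega^2_{\kappa/k})^{\otimes2}.
\]
Consider the two changes of coordinates
\begin{equation}\label{eq:charts}
\begin{aligned}
(x,y,u,t)&\longmapsto(x/u^2,\ y/u^3,\ 1/u,\ t),\\
(x,y,u,t)&\longmapsto(t^4x,\ y,\ u,\ 1/t).
\end{aligned}
\end{equation}
After the first, the new coordinates satisfy \eqref{eq:X} with $\alpha$ and
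$\beta$ interchanged, which does not affect $\delta$.
After the second they satisfy \eqref{eq:X} itself, because
$b(1/t)=-t^{-6}b(t)$.
The form $\omega$ is multiplied by $-u$ and by $-t^{-2}$, respectively.
In both cases $\Theta$ is unchanged.

\subsection{Absence of poles}
Let $R$ be a discrete valuation ring containing $k$, with fraction field $M$,
uniformizer $\pi$ and normalized valuation $v$.
Assume that $\Omega^1_{R/k}$ is free of finite rank.
If $N$ is a finite free $R$-module and $\theta\in N\otimes_RM$, let
$v(\theta)\in\Z\cup\{\infty\}$ be the supremum of the integers $n$ with
$\theta\in\pi^nN$. We use this for $N=\Omega^1_{R/k}$, $\Omega^2_{R/k}$ and
$(\Omega^2_{R/k})^{\otimes2}$.
For $g\in M^\times$ we have $dg/g\in\Z\cdot d\pi/\pi+\Omega^1_{R/k}$. Hence
\begin{equation}\label{eq:log}
v(dg)\ge v(g)-1,\qquad v(dg\wedge dh)\ge v(g)+v(h)-1
\end{equation}
for $g,h\in M^\times$. Of course $v(dg)\ge0$ if $g\in R$.

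\begin{proposition}\label{prop:regular}
For every $k$-embedding $\kappa\hookrightarrow M$, we have $v(\Theta)\ge0$.
\end{proposition}

\begin{proof}
Using \eqref{eq:charts}, we may assume $u,t\in R$. Put
\[
e=v(b)\ge0,\qquad e'=\max(e-1,0).
\]
If $e>0$, then $b'$ is a unit by \eqref{eq:coprime}, and $dt=db/b'$.
So $v(dt)\ge e'$ in all cases. We shall prove that
\begin{equation}\label{eq:bound}
v(\Theta)\ge2e'-\tfrac23e .
\end{equation}
The right hand side is $0$ if $e=0$, and is $\frac43e-2\ge-\frac23$ if $e\ge1$.
As $v(\Theta)$ is an integer or $\infty$, this will prove the proposition.

Suppose first that $v(y)<0$. Then \eqref{eq:X} gives $3v(x)+2e=2v(y)$, and the
first expression in \eqref{eq:omega} gives $v(\omega)\ge e'-v(y)$. Thus
\[
v(\Theta)\ge2e'-\tfrac23e-\tfrac43v(y),
\]
which implies \eqref{eq:bound}.

Suppose now that $v(y)\ge0$. Then \eqref{eq:X} gives $v(x)\ge-\frac23e$, so it
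suffices to show that $v(\omega)\ge e'$.
If $y$ or $f'$ is a unit, this follows from the first or the second expression
in \eqref{eq:omega}. Assume that neither is a unit.
Then $f$ is a unit by \eqref{eq:coprime}, and so is $b^2x^3=y^2-f$.
If $b'$ is a unit, then $v(bb'x^3)=-e$, and the third expression gives
$v(\omega)\ge e\ge e'$.

There remains the case where $y$, $f'$ and $b'$ all lie in the maximal ideal.
By \eqref{eq:coprime}, the elements $b$, $b''$ and $f''$ are then units.
In particular $e=e'=0$.
From $df'=f''du$, $db'=b''dt$, $v(b')\ge1$ and \eqref{eq:log}, we get
\begin{align*}
v(du\wedge dt)&=v(df'\wedge db')\ge v(f'),\\
v(dy\wedge dt)&=v(dy\wedge db')\ge v(y).
\end{align*}
The first two expressions in \eqref{eq:omega} now give
$v(\omega)\ge v(f')-v(y)$ and $v(\omega)\ge v(y)-v(f')$.
Hence $v(\omega)\ge0$, as required.
\end{proof}

\subsection{Descent along Frobenius}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
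It is enough to show that the hypotheses imply
\begin{equation}\label{eq:descent}
\kappa\subset L(s^3).
\end{equation}
Indeed, $du\wedge dt$ is then nonzero in $\Omega^2_{L(s^3)/k}$, since its image
in $\Omega^2_{L(s)/k}$ is nonzero. So the hypotheses hold again with $s^3$ in
place of $s$. By induction, $\kappa\subset\bigcap_nL(s^{3^n})=L$.

We have
\[
\Omega^1_{\P^1_L/k}\cong(\Omega^1_{L/k}\otimes_L\sO)\oplus\sO(-2).
\]
This sheaf is locally free of finite rank.
By Proposition \ref{prop:regular}, applied to the local rings of $\P^1_L$ at its
closed points, $\Theta$ is a global section of
$(\Omega^2_{\P^1_L/k})^{\otimes2}$.
The latter is the direct sum of $(\Omega^2_{L/k})^{\otimes2}\otimes_L\sO$ and of
line bundles of negative degree. Therefore
\begin{equation}\label{eq:constant}
\Theta\in(\Omega^2_{L/k})^{\otimes2}.
\end{equation}

Since $\Theta=x\cdot\omega\otimes\omega$ with $x\ne0$ and $\omega\neq0$, it
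follows that $\omega$ lies in the subspace $\Omega^2_{L/k}\otimes_LL(s)$ of
$\Omega^2_{L(s)/k}$.
Its contraction with the derivation $\partial=\partial/\partial s$ thus
vanishes:
\[
(\partial u)\,dt-(\partial t)\,du=0 .
\]
As $du$ and $dt$ are linearly independent, we get $\partial u=\partial t=0$.
Then $\partial y=0$ by \eqref{eq:diff}. In other words, $u,t,y\in L(s^3)$.

For $g\in L(s^3)$, the element $dg\in\Omega^1_{L(s)/k}$ belongs to
$\Omega^1_{L/k}\otimes_LL(s^3)$, because $d(s^3)=0$.
Hence $\omega\otimes\omega$ is a nonzero element of
$(\Omega^2_{L/k})^{\otimes2}\otimes_LL(s^3)$.
Choose an $L$-basis of $(\Omega^2_{L/k})^{\otimes2}$ and compare a nonzero
coordinate on the two sides of $\Theta=x\cdot\omega\otimes\omega$.
By \eqref{eq:constant} we find $x\in L(s^3)$.
This proves \eqref{eq:descent}.
\end{proof}

\section{Universal $\CH_0$-triviality}\label{sec:CH0}

We return to the complex numbers and prove Theorem \ref{thm:main} (2).
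We show first that $A_0(X_F)$ is killed by $3$, and then that it vanishes after
inverting $2$.

\subsection{A cover of degree three}

\begin{lemma}\label{lem:three}
We have $3A_0(X_F)=0$ for every field $F\supset\CC$.
\end{lemma}

\begin{proof}
By (Z\ref{Z2}) we may assume that $t$ defines a morphism $p\colon X\to\P^1$.
Let $S$ be the surface $y^2=x^3+f(u)$, completed to a sextic in $\P(1,1,2,3)$.
As $f$ has six distinct roots, $S$ is a smooth del Pezzo surface of degree one,
and so it is rational.
Let $r\colon C\to\P^1$ be the smooth projective curve $w^3=b(t)^2$.
The rational map
\[
q\colon S\times C\dashrightarrow X,\qquad
((x,y,u),(w,t))\longmapsto(x/w,y,u,t)
\]
identifies $S\times C$ birationally with $X\times_{\P^1}C$. It has degree three.
We have $\pr_{C*}q^*=r^*p_*$ on cycles supported in a small open subset, and
hence on $\CH_0(X_F)$ by (Z\ref{Z1}).
If $z\in A_0(X_F)$, then $p_*z=0$.
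Since $\pr_{C*}$ is an isomorphism by (Z\ref{Z2}), we get $q^*z=0$, and
$3z=q_*q^*z=0$.
\end{proof}

\subsection{Two conic bundles}
For a function field $E/\CC$ in one variable, an element $a\in E^\times$ and a
nonzero polynomial $g\in\CC[u]$, define
\[
K(E,a,g):=E(u,x)(y),\qquad y^2=ax^3+g(u).
\]
Thus $\CC(X)=K(\CC(t),b^2,f)$.
Write $a\equiv a'$ if $a/a'$ is a cube in $E$.
In that case $K(E,a,g)\cong K(E,a',g)$, by rescaling $x$.

\begin{lemma}\label{lem:base}
The field $K(\CC(m),a,f)$ is trivial away from $2$ for each of
\[
a=m,\qquad a=m^2-1,\qquad a=(m^2-1)^2 .
\]
\end{lemma}

\begin{proof}
For $a=m$, the equation can be solved for $m$, so the field is $\CC(u,x,y)$.
For $a=m^2-1$, put $w=mx$. The equation becomes
\[
y^2=xw^2-x^3+f(u).
\]
This is a smooth conic over $\CC(u,x)$, and Lemma \ref{lem:conic} applies.

Now let $a=(m^2-1)^2$ and $E=\CC(m)$.
Write $f(u)=g_1(u^2)$ and put $g_2(U)=U^3g_1(1/U)$. Both $g_1$ and $g_2$ have
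degree three.
The involutions $u\mapsto-u$ and $y\mapsto-y$ of $K(E,a,f)$ generate a group
$(\Z/2)^2$. The fixed fields of its three involutions are
\begin{gather*}
E(u,x),\qquad E(u^2,x,y)\cong K(E,a,g_1),\\
E(u^{-2},x/u^2,y/u^3)\cong K(E,a,g_2).
\end{gather*}
The first is purely transcendental over $\CC$.
By Lemma \ref{lem:klein}, it suffices to treat $K(E,a,g)$ for a polynomial $g$
of degree three. After translating $u$, we may write
\[
g(u)=u\,h(u),\qquad h(u)=h_2u^2+h_1u+h_0,\qquad h_2\ne0 .
\]

Put $\sigma=1/(m^2-1)$ and $\xi=x/\sigma$. Then
\[
y^2=\sigma\xi^3+u\,h(u),\qquad m^2=(\sigma+1)/\sigma .
\]
We apply Lemma \ref{lem:klein} again, now to $m\mapsto-m$ and $y\mapsto-y$.
Two of the three fixed fields are $\CC(m,u,\xi)$ and
$\CC(\sigma,u,\xi,y)=\CC(u,\xi,y)$, and they are purely transcendental.
The third is generated by $\sigma,u,\xi$ and $z=y/(m\sigma)$, which satisfy
\[
\sigma(\sigma+1)z^2=\sigma\xi^3+u\,h(u).
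\]
It is also generated by $u$, $z$, $\lambda=\sigma z/u$ and $\mu=\xi/z$.
Substituting and dividing by $u$, we obtain
\begin{equation}\label{eq:second-conic}
\lambda^2u+\lambda z=\lambda\mu^3z^2+h(u).
\end{equation}
Regard \eqref{eq:second-conic} as a conic in $(u,z)$ over the rational function
field $\CC(\lambda,\mu)$. Completing the two squares leaves the constant term
\[
h_0-\frac{(h_1-\lambda^2)^2}{4h_2}-\frac{\lambda}{4\mu^3}\neq0,
\]
so the conic is smooth. As the coefficient of $u^2$ is a nonzero constant,
\eqref{eq:second-conic} defines an integral hypersurface in $\A^4$.
Our field has transcendence degree three, so it is the function field of this
hypersurface. It is trivial away from $2$ by Lemma \ref{lem:conic}.
\end{proof}

\subsection{The symmetries of the octahedron}
Let $E/E_0$ be Galois with group $(\Z/2)^2$ and intermediate fields
$E_1,E_2,E_3$, and let $a\in E_0^\times$.
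The surface $y^2=ax^3+f(u)$ is geometrically integral over $E_0$.
Hence $K(E,a,f)/K(E_0,a,f)$ is Galois with the same group, and its intermediate
fields are the $K(E_i,a,f)$. By Lemma \ref{lem:klein},
\begin{equation}\label{eq:principle}
\text{if all $K(E_i,a,f)$ are trivial away from $2$, so is $K(E,a,f)$.}
\end{equation}
We use this twice.

\begin{lemma}\label{lem:four}
The field $K(\CC(s),s-s^{-1},f)$ is trivial away from $2$.
\end{lemma}

\begin{proof}
Put $\rho=(s-s^{-1})^2$. The extension $\CC(s)/\CC(\rho)$ is Galois with group
$\{s\mapsto\pm s^{\pm1}\}$, and $s-s^{-1}\equiv\rho^2$ in $\CC(s)$.
The three intermediate fields are $\CC(m)$ for the following values of $m$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
m&\rho&\rho^2\text{ modulo cubes in }\CC(m)\\ \hline
s-s^{-1}&m^2&m\\
(s+s^{-1})/2&4(m^2-1)&(m^2-1)^2\\
(s^2+1)/(s^2-1)&4/(m^2-1)&m^2-1
\end{array}
\]
The claim follows from Lemma \ref{lem:base} and \eqref{eq:principle} with
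$a=\rho^2$.
\end{proof}

\begin{proposition}\label{prop:away}
The field $\CC(X)=K(\CC(t),b^2,f)$ is trivial away from $2$.
\end{proposition}

\begin{proof}
Put $\tau=t^2+t^{-2}$. The extension $\CC(t)/\CC(\tau)$ is Galois with group
$\{t\mapsto\pm t^{\pm1}\}$, and
\[
b^2=t^6(t^2-t^{-2})^2\equiv\tau^2-4\quad\text{in }\CC(t).
\]
The three intermediate fields are $\CC(s)$ for the following values of $s$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
s&\tau&\tau^2-4\\ \hline
(t+t^{-1})/2&4s^2-2&16s^2(s^2-1)\\
(t-t^{-1})/(2\sqrt{-1})&2-4s^2&16s^2(s^2-1)\\
(t^2+1)/(t^2-1)&2(s^2+1)/(s^2-1)&16s^2/(s^2-1)^2
\end{array}
\]
In each case $\tau^2-4\equiv s-s^{-1}$ in $\CC(s)$.
We conclude by Lemma \ref{lem:four} and \eqref{eq:principle} with $a=\tau^2-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
By Lemma \ref{lem:three} and Proposition \ref{prop:away}, every element of
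$A_0(X_F)$ is killed by $3$ and by a power of $2$. So $A_0(X_F)=0$.
As $X$ has a complex point, $\CH_0(X_F)=\Z$.
\end{proof}

\section{Unirationality}\label{sec:unirat}

It remains to prove Theorem \ref{thm:main} (1).
We dominate the generic fibre of $t$ by a cubic surface, using Cayley's syzygy
between the covariants of a binary cubic, as in Mordell's classical treatment
of the equation $y^2=x^3+k$.

\begin{lemma}\label{lem:clebsch}
There are polynomials $c,q\in\CC[u]$ of degree at most two such that
$f=c^2-q^3$.
\end{lemma}

\begin{proof}
For $\gamma\in\CC$, put $q=-(u^2+\gamma)$. Then
\[
f+q^3=(\alpha-3\gamma)u^4+(\beta-3\gamma^2)u^2+(1-\gamma^3).
\]
The discriminant of the right hand side, as a quadratic in $u^2$, is a
polynomial in $\gamma$ with leading term $-3\gamma^4$.
If $\gamma$ is one of its roots, the right hand side is a square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
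With $c$ and $q$ as in Lemma \ref{lem:clebsch}, define in $\CC[u,z]$
\begin{align*}
\Phi&=z^3-3qz-2c,\\
H&=qz^2+2cz+q^2,\\
G&=cz^3+3q^2z^2+3qcz+2c^2-q^3 .
\end{align*}
Expanding both sides verifies the syzygy
\begin{equation}\label{eq:syzygy}
G^2=H^3+(c^2-q^3)\Phi^2=H^3+f\Phi^2 .
\end{equation}

The polynomial $\Phi$ has total degree three.
The plane cubic $\Phi=0$ is a triple cover of the $u$-line, and the discriminant
of this cover is $-108f$, a sextic with six distinct roots.
A singular point of the cubic would give a multiple root, so the cubic is
smooth. Hence
\[
Y\colon\quad b(t)^2w^3=\Phi(u,z)
\]
is an affine open subset of a smooth cubic surface over $\CC(t)$.
It has rational points with $w=0$, so it is unirational over $\CC(t)$ by the
theorem of Segre and Koll\'ar \cite[Theorem 1]{K02}.
Therefore $Y$ is unirational as a complex threefold.

On $Y$, put $x=Hw/\Phi$ and $y=G/\Phi$. By \eqref{eq:syzygy},
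\[
y^2-f=\frac{H^3}{\Phi^2}=b^2\,\frac{H^3w^3}{\Phi^3}=b^2x^3 .
\]
This defines a rational map $Y\dashrightarrow X$ that preserves $u$ and $t$.
The function $y$ does not belong to $\CC(u,t)$.
Otherwise \eqref{eq:syzygy} would make $H^3$ a multiple of $\Phi^2$ in
$\CC(u,t)[z]$, which is impossible because $\Phi$ is squarefree of degree three
in $z$, while $H$ is nonzero of degree at most two.
Being a non-constant rational function of $z$, the element $y$ is
transcendental over $\CC(u,t)$.
So the map is dominant, and $X$ is unirational.
\end{proof}

\end{document}
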